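\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\la{\langle}
\def\ra{\rangle}
\def\res{\mathop{\rm res}\nolimits}

\begin{document}

\centerline{\bf Gravitational fields with a polynomial first integral}
\bigskip\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} We determine the Newtonian fields of bounded bodies in which the motion of a particle has a nonclassical first integral polynomial in the velocity. We assume neither a symmetry of the body nor a bound on the degree. These fields are those of two fixed centers, which may be real, complex conjugate or coalescent, and one family of triaxial fields. All of them are integrable by quadratic first integrals. The classification remains true if the first integral is only given on one level of positive energy. The proof extends the first integral beyond infinity by central projection, and then expands it along the isotropic directions.

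\bigskip
\centerline{\bf 1. Introduction}
\bigskip

A particle which moves outside a bounded body at rest obeys the equation
$$\ddot q=\nabla U,\eqno(1.1)$$
where the force function $U$ is real and harmonic on the exterior ${\cal U}$ of a ball of $\R^3$, and is equivalent to $M/\|q\|$ at infinity. We assume throughout that the total mass $M$ is not zero. The energy $H=\|\dot q\|^2/2-U$ is conserved. If $U$ is invariant under the rotations about an axis, the angular momentum $L$ about this axis is conserved as well. We call {\it classical} the polynomials in $H$ and, when there is such an axis, the polynomials in $H$ and $L$. For which $U$ is there a first integral which is polynomial in the velocity and is not classical?

Three families of such fields are known.

(i) The field of two fixed centers,
$$U={m_1\over\|q-c_1\|}+{m_2\over\|q-c_2\|},$$
where the pairs $(m_1,c_1)$ and $(m_2,c_2)$ are either real or complex conjugate. Here $\|q-c\|^2$ means $\sum(q_i-c_i)^2$.

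(ii) The field of a mass and a dipole placed at the same point,
$$U={M\over\|q-c\|}+{\la d,q-c\ra\over\|q-c\|^3}.$$
It is a limit of (i). For $d=0$ it is the Kepler field.

(iii) The triaxial field
$$U=M\,{\sqrt{(x_1+a_1)(x_1+a_2)(x_1+a_3)}\over(x_1-x_2)(x_1-x_3)}.$$
Here $a_1,a_2,a_3$ are distinct real numbers, and $x_1>x_2\geq x_3$ are the roots of $\sum q_i^2/(x+a_i)=1$, the $q_i$ being coordinates in some orthonormal affine frame.

The real case of (i) is Euler's problem. The complex case goes back to Darboux \cite{Dar}. It entered satellite theory, as a model of the oblate Earth, with Vinti \cite{Vin} and with Aksenov, Grebenikov and Demin \cite{AGD}. As far as we know, (iii) is due to Madden \cite{Mad}, who looked for harmonic functions separating the Hamilton--Jacobi equation. The three families separate respectively in spheroidal, spherical and ellipsoidal coordinates. Each of these fields thus has three independent first integrals in involution, of degree at most two. We will call them the {\it separable fields}.

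We prove that the list is complete: {\it if $U$ is not one of the separable fields, every first integral of $(1.1)$ which is polynomial in the velocity is classical.} In particular, a single nonclassical first integral, of any degree, forces integrability.

The question has attracted attention as the Newtonian form of a question about black holes, Euler's quadratic integral being the analogue of Carter's constant. Flanagan and Hinderer \cite{FlH} obtained obstructions to such a constant at first order in a multipole perturbation. Will \cite{Wil} proved that among the axisymmetric fields, only that of two centers has a quadratic first integral of a certain prescribed form. The closest work to ours is by Markakis \cite{Mar}, who studied axisymmetric fields degree by degree. He settled degree two, assuming also an equatorial symmetry, and showed that degree four gives no new field. To our knowledge, no classification was available in arbitrary degree, even with these symmetries. On the relativistic side, which we do not treat, computer algebra excludes first integrals of low degree for particular metrics (see \cite{KM1}, \cite{Vol}).

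There are also nonintegrability theorems for particular fields, such as that of $n$ centers (see \cite{Bol}, \cite{KnT}) or the $J_2$ problem (see \cite{IrS}). They allow a wider class of first integrals than ours. But they use the singularities or the special orbits of a given field, and here we know nothing about $U$ inside the ball.

We therefore work at infinity, with the tools of Albouy's projective dynamics \cite{Al2}. Two ideas are borrowed from that paper. The first is that a first integral takes the same value at the two ends of an arc of orbit, so that polynomiality in the velocity at one end gives regularity in the position at the other (\cite{Al2}, Lemma 2.1 and Proposition 2.3, where the idea is attributed to Chenciner). The second is that a central projection, together with a change of time, lets the orbits pass through infinity (\cite{Al2}, Sections 7 and 10, and \cite{Al1}). Together they show that a polynomial first integral has no monodromy around infinity.

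{\bf Sections 2 to 5} establish this fact and draw two consequences from it. We encode the field by a function $\alpha$ of two complex variables, and the first integral by a polynomial $\phi$, its symbol. We obtain one condition on $\phi$ which is linear in $\alpha$, and another which is quadratic.

{\bf Sections 6 to 9} solve these conditions. The first shows that, unless the symbol comes from a rotational symmetry, $\alpha$ is an algebraic function with finitely many poles. The second shows that there are at most two poles. The precise statements are Theorem 9.1 and Corollary 9.2.

\bigskip
\centerline{\bf 2. First integrals beyond infinity}
\bigskip

We place the origin at the center of mass and set $r=\|q\|$. The multipole expansion of the field is
$$U=\sum_{l\geq0}{Y_l(q)\over r^{2l+1}}={1\over r}\,\tilde U\Bigl({q\over r^2}\Bigr),\qquad Y_0=M,\quad Y_1=0,\eqno(2.1)$$
where $Y_l$ is a real harmonic polynomial, homogeneous of degree $l$, and $\tilde U=\sum Y_l$ is analytic near the origin. We fix an energy $E>0$. Enlarging the ball if necessary, we assume that $U$ is bounded and that $E+U>0$ on ${\cal U}$.

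{\bf 2.1. Definition.} A {\it first integral of energy $E$} is a complex valued function $F$ on the level $H=E$ over ${\cal U}$, constant along the orbits, with the following property. There is an integer $N$ such that, for each $q\in{\cal U}$, the function $F(q,\cdot)$ is the restriction to the sphere of velocities of a polynomial of degree at most $N$. The least such $N$ is the {\it degree} of $F$.

No continuity in $q$ is required. A first integral of degree zero is clearly constant.

{\bf 2.2. Lemma.} A first integral of energy $E$ is real analytic.

{\sl Proof.} The orbits of energy $E$ are the geodesics of the analytic metric $(E+U)\|dq\|^2$. Fix $q^0\in{\cal U}$. Choose $(N+1)^2$ directions such that a polynomial of degree at most $N$ on the sphere is determined by its values at these directions. On the geodesic leaving $q^0$ in the $k$-th direction, choose a point $q^k\neq q^0$ close to $q^0$. Any $q$ near $q^0$ is joined to $q^k$ by a short orbit, whose initial and final velocities $v_k(q)$ and $w_k(q)$ are analytic in $q$. We have
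$$F\bigl(q,v_k(q)\bigr)=F\bigl(q^k,w_k(q)\bigr).$$
The right-hand side is analytic in $q$, since $F(q^k,\cdot)$ is a fixed polynomial. We recover $F(q,\cdot)$ from these values by interpolation.\qed

This is the exchange argument of \cite{Al2}, for curved orbits. A similar interpolation is used in \cite{KM2}.

{\bf 2.3. The cylindric screen.} Consider $\R^3$ as the hyperplane $\{1\}\times\R^3$ of $\R^4$, and project it centrally on the cylinder $\R\times S^2$. The point $q$ is sent to $(u,n)=(1/r,q/r)$. The corresponding change of time is $d\tau=dt/r^2$. Set $v=\dot r$ and $P=r^2\dot n$. With a prime for $d/d\tau$, Equation $(1.1)$ becomes
$$u'=-v,\quad v'=u\|P\|^2-{\partial U\over\partial u},\quad n'=P,\quad P'=-\|P\|^2n+u^{-2}\nabla_nU,\eqno(2.2)$$
where $\nabla_n$ is the gradient on $S^2$. By $(2.1)$, $U=u\,\tilde U(un)$, so $\nabla_nU$ is divisible by $u^2$. System $(2.2)$ is thus analytic across $u=0$. The energy level is
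$$v^2+u^2\|P\|^2=2(E+U).\eqno(2.3)$$
Using $(2.3)$ to eliminate $v^2$, we write a first integral of degree $N$, in a unique way, as
$$F=F^+(P)+vF^-(P).\eqno(2.4)$$
Here $F^+$ and $F^-$ are polynomials in $P$, of degrees at most $N$ and $N-1$, whose coefficients depend on $(u,n)$.

{\bf 2.4. Proposition.} The coefficients of $F^+$ and $F^-$ extend analytically to a neighborhood of the sphere $u=0$.

{\sl Proof.} At a point of the level $(2.3)$ where $u=0$, we have $u'=\pm\sqrt{2E}\neq0$. The flow of $(2.2)$, for a small fixed time of the suitable sign, sends a neighborhood of this point into the region $u>0$. Composing $F$ with this flow gives an analytic function on the neighborhood. It agrees with $F$ where $u>0$, because $u$ is monotone on the arcs involved. The coefficients in $(2.4)$ are obtained by interpolation from the values of $F$ at finitely many $P$'s, with both signs of $v$. So they extend as well.\qed

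\bigskip
\centerline{\bf 3. The field along the isotropic directions}
\bigskip

We introduce complex coordinates $(\eta,\lambda,y)$ by
$$q_1+iq_2=y,\qquad q_1-iq_2=\eta-\lambda^2y,\qquad q_3=\lambda y.$$
Equivalently $q=y\,\nu(\lambda)+\eta\,e$, with the isotropic vectors
$$\nu(\lambda)=\Bigl({1-\lambda^2\over2},{1+\lambda^2\over2i},\lambda\Bigr),\qquad e=\Bigl({1\over2},{i\over2},0\Bigr).$$
We have $r^2=\eta y$, $\;q/r^2=\nu/\eta+e/y$, and
$$\|dq\|^2=d\eta\,dy+y^2d\lambda^2,\qquad \Delta=4\partial_\eta\partial_y+{2\over y}\partial_\eta+{1\over y^2}\partial_\lambda^2.$$
By $(2.1)$, for bounded $\lambda$ and large $\eta$, the function $U$ is $y^{-1/2}$ times a power series in $1/y$. The leading coefficient is
$$\alpha(\eta,\lambda)=\sum_{l\geq0}M_l(\lambda)\,\eta^{-l-1/2},\qquad M_l(\lambda)=Y_l\bigl(\nu(\lambda)\bigr).\eqno(3.1)$$
Let $A$ be the termwise primitive of $\alpha$ with respect to $\eta$. All the coefficients of the series contain only half-integer powers of $\eta$, and the term in $y^{-5/2}$ of $\Delta U=0$ gives
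$$U=\alpha\,y^{-1/2}+{1\over4}A_{\lambda\lambda}\,y^{-3/2}+O(y^{-5/2}).\eqno(3.2)$$

A harmonic polynomial is determined by its restriction to the isotropic cone. Consequently $\alpha$ determines $U$. Each $M_l$ is a polynomial of degree at most $2l$, with $M_0=M$ and $M_1=0$. The polynomials of degree at most two are the $\la c,\nu(\lambda)\ra$, $c\in\C^3$. Generating functions such as $\alpha$ are used in general relativity under the name of null data (see \cite{BaH}, \cite{Fri}).

{\bf 3.1. The separable fields.} A unit mass at $c$ has $\alpha=(\eta-z)^{-1/2}$, where $z=2\la c,\nu\ra$. A dipole $d$ at $c$ has $\alpha=\la d,\nu\ra(\eta-z)^{-3/2}$. This gives $\alpha$ for the fields (i) and (ii).

For (iii), set $\Pi(x)=\prod(x+a_i)$ and $W=1-\sum q_i^2/(x+a_i)$. Then $U/M$ is the residue of $\Pi^{-1/2}W^{-1}dx$ at $x_1$. It is harmonic because
$$\Pi^{-1/2}\Delta W^{-1}=-4\,\partial_x\bigl(\Pi^{-1/2}W^{-2}\bigr).$$
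With $X=q/r^2$ and $x=r^2\omega$ we have
$$W=1-{1\over\omega}+\sum_i{a_iX_i^2\over\omega(\omega+a_i\|X\|^2)}.$$
At $X=\nu/\eta$ this is $1-1/\omega+z^2/(4\eta^2\omega^2)$, where $z^2=4\sum a_i\nu_i^2$. The residue at the root $\omega$ close to $1$ gives
$$\alpha={M\over2}\Bigl((\eta-z)^{-1/2}+(\eta+z)^{-1/2}\Bigr),\qquad z^2=4\sum a_i\nu_i^2.\eqno(3.3)$$
Here the $\nu_i$ are the components of $\nu$ in the frame which defines (iii). If two of the $a_i$ are equal, $z^2$ is the square of a polynomial, and $(3.3)$ belongs to (i) or (ii).

{\bf 3.2. Lemma.} Suppose that, for $\lambda$ in some open set, either
$$\alpha=m_1\bigl(\eta-z_1(\lambda)\bigr)^{-1/2}+m_2\bigl(\eta-z_2(\lambda)\bigr)^{-1/2}$$
with constant $m_1$ and $m_2$, or
$$\alpha=M\bigl(\eta-z(\lambda)\bigr)^{-1/2}+d(\lambda)\bigl(\eta-z(\lambda)\bigr)^{-3/2}.$$
Then $U$ is a separable field.

{\sl Proof.} Write $(\eta-z)^{-1/2}=\sum\gamma_lz^l\eta^{-l-1/2}$, where all the $\gamma_l$ are positive. In the first case we may assume $m_1m_2\neq0$ and $z_1\neq z_2$, since otherwise we are in the second. As $M_1=0$, we have $z_1=m_2\kappa$ and $z_2=-m_1\kappa$ for some function $\kappa$. Then
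$$M_2=\gamma_2Mm_1m_2\kappa^2,\qquad M_3=\gamma_3Mm_1m_2(m_2-m_1)\kappa^3.$$
If $m_1=m_2$, then $z_1^2$ is a real multiple of $Y_2(\nu)$. Diagonalizing $Y_2$, we recognize $(3.3)$. If $m_1\neq m_2$, then $\kappa$ is rational and its square is a polynomial of degree at most four. So $\kappa$ is a polynomial of degree at most two, and $U$ is the field of two complex masses at two complex points. These masses and points are determined by $\alpha$. Since $U$ is real, they are permuted by conjugation.

In the second case $M_1=0$ gives $d=-Mz/2$, and then $M_l=(1-l)\gamma_lMz^l$. The cases $l=2$ and $l=3$ show as above that $z=2\la c,\nu\ra$, and $c$ is real for the same reason. We get (ii).\qed

\bigskip
\centerline{\bf 4. The symbol of a first integral}
\bigskip

Let $F$ be a first integral of energy $E$ and of degree $N\geq1$. Call $p$, $\pi$ and $p_y$ the momenta conjugate to $\eta$, $\lambda$ and $y$, so that $\|\dot q\|^2=4pp_y+\pi^2/y^2$. On the complex energy level we have $p_y=-h$, where
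$$h={\pi^2\over4py^2}-{E+U\over2p}.$$
If we take $y$ as the time, the motion is Hamiltonian, with Hamiltonian $h$ and bracket
$$\{f,g\}=f_\eta g_p-f_pg_\eta+f_\lambda g_\pi-f_\pi g_\lambda.$$
The function $\Phi(\eta,\lambda,y,p,\pi)$ obtained by substituting $p_y=-h$ in $F$ satisfies $\Phi_y+\{\Phi,h\}=0$, by analytic continuation.

{\bf 4.1. A loop around infinity.} Set $\theta=(\eta/y)^{1/2}$. Then $u=\theta/\eta$ and $n=\nu/\theta+\theta e$. When $\lambda=0$ and $|\theta|=1$, the vector $n$ is real. By Proposition 2.4, the coefficients of $\Phi$ are therefore holomorphic and {\it single valued} in $(\eta,\lambda,\theta)$ when $|\eta|$ is large, $|\lambda|$ is small and $|\theta|$ is close to $1$. For fixed $\eta$ and $\lambda$, they are Laurent series in $y^{1/2}$, with no logarithm.

The function $\Phi$ is a polynomial in $\pi$, $p$ and $1/p$. Its homogeneous components in $(p,\pi)$ have degrees between $-N$ and $N$. We call $\Phi_j$ the component of degree $N-2j$, so that $\Phi_j=0$ for $j>N$. The component $\Phi_0$ is the part of degree $N$ of $(2.4)$, restricted to the cone $v^2+u^2\|P\|^2=0$. It is not zero, because a nonzero polynomial of degree at most one in $v$ cannot vanish on this cone.

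{\bf 4.2. Removing the isotropic motion.} Set $s=\pi/p$. The flow of the first term of $h$, starting from $y=\infty$, is the canonical transformation
$$(\eta,\lambda,p,\pi)\longmapsto\Bigl(\eta+{s^2\over4y},\,\lambda-{s\over2y},\,p,\,\pi\Bigr).\eqno(4.1)$$
For $|s|<1$ it moves $(\eta,\lambda)$ very little, so we may compose $\Phi_j$ with it on a slightly smaller domain. We call $\Psi_j$ the result. It is again homogeneous of degree $N-2j$, and a Laurent series in $y^{1/2}$. The new Hamiltonian is the second term of $h$, composed with $(4.1)$. By $(3.2)$ it is
$$K=K_0+K_1y^{-1/2}+K_3y^{-3/2}+K_5y^{-5/2}+\cdots,$$
$$K_0=-{E\over2p},\qquad K_1=-{\alpha\over2p},\qquad K_3=-{D^2A\over8p},\qquad D=\partial_\lambda-s\,\partial_\eta.$$
It is homogeneous of degree $-1$. The equation of the first integral thus gives
$$\partial_y\Psi_0=0,\qquad\partial_y\Psi_{j+1}=-\{\Psi_j,K\}.\eqno(4.2)$$
We call $\phi=\Psi_0$ the {\it symbol} of $F$. It is a nonzero function of $(\eta,\lambda,p,\pi)$. The symbol of a product is the product of the symbols.

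By induction, $(4.2)$ shows that
$$\Psi_j={\cal A}_jy^j+{\cal B}_jy^{j-1/2}+\hbox{lower powers of }y,$$
with ${\cal A}_0=\phi$ and ${\cal B}_0=0$. The {\it finite} sums ${\cal A}=\sum{\cal A}_jy^j$ and ${\cal B}=\sum{\cal B}_jy^{j-1/2}$ satisfy
$${\cal A}_y+\{{\cal A},K_0\}=0,\qquad{\cal B}_y+\{{\cal B},K_0\}=-y^{-1/2}\{{\cal A},K_1\}.\eqno(4.3)$$

{\bf 4.3. Proposition.} The symbol has the form
$$\phi=\sum_{i=0}^NC_i(\eta,\lambda)\,p^i\pi^{N-i},\eqno(4.4)$$
where $C_i$ is holomorphic in $\lambda$ and is a polynomial in $\eta$ of degree at most $i$.

{\sl Proof.} We have $\Phi_0=\phi(\eta-s^2/4y,\lambda+s/2y,p,\pi)$. The right-hand side is holomorphic in $1/y=\theta^2/\eta$ for $|\theta|\leq1$. So $\phi$ is the mean value of $\Phi_0$ on the circle $|\theta|=1$. As $\Phi_0/p^N$ is a polynomial in $s$ of degree at most $2N$, we get an expression like $(4.4)$, with $i$ running from $-N$ to $N$.

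Fix $\pi$, take $p=1/\eta$ and let $\eta$ tend to infinity, with $|\theta|=1$. On the isotropic cone, $yp_y=-\pi^2\theta^2/4$. Now $rv$ and $P$ are linear in $(\eta p,\pi,yp_y)$, with coefficients depending only on $(\lambda,\theta)$. So $v$ and $P$ remain bounded, and so does $\Phi_0$ by Proposition 2.4. Hence $C_i=O(\eta^i)$.

Finally, the first equation $(4.3)$ gives
$${\cal A}=\phi(\eta-T,\lambda,p,\pi),\qquad T={Ey\over2p^2}.\eqno(4.5)$$
As ${\cal A}$ is a polynomial in $y$ and $E\neq0$, each $C_i$ is a polynomial in $\eta$. The estimate shows that $C_i=0$ for $i<0$, and that $\deg C_i\leq i$ for $i\geq0$.\qed

\bigskip
\centerline{\bf 5. Two conditions on the symbol}
\bigskip

The first condition expresses that the sum ${\cal B}$ is finite. For a holomorphic function $f$ of $\eta$, and for $\zeta$ close to $\eta$, we define the Abel transform
$$I[f](\eta,\zeta)=\int_0^1x^{-1/2}f\bigl(\zeta+x(\eta-\zeta)\bigr)\,dx.$$

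{\bf 5.1. Proposition.} The function
$$\phi_p\,I[\alpha_\eta]+\phi_\pi\,I[\alpha_\lambda],\eqno(5.1)$$
where $\phi_p$ and $\phi_\pi$ are evaluated at $(\zeta,\lambda,p,\pi)$, is a polynomial in $\zeta$ of degree at most $N$.

{\sl Proof.} Set $\zeta=\eta-T$. The variables $(\zeta,\lambda,p,\pi)$ are canonical. In these variables, the operator $\partial_y+\{\cdot,K_0\}$ is simply $\partial_y$, and ${\cal A}=\phi(\zeta,\lambda,p,\pi)$. The second equation $(4.3)$ has only one solution which is $y^{1/2}$ times a power series in $y$. This solution is ${\cal B}=\{\phi,Z\}$, where
$$Z={1\over2p}\int_0^yx^{-1/2}\alpha\Bigl(\zeta+{Ex\over2p^2},\lambda\Bigr)dx={1\over\sqrt{2E}}\int_0^Tx^{-1/2}\alpha(\zeta+x,\lambda)\,dx.$$
In the last expression $p$ appears only through $T$, and $T_p=-2T/p$. Thus
$$-\sqrt{2E}\;T^{-1/2}{\cal B}={2\over p}\,\alpha(\eta,\lambda)\,\phi_\zeta+\phi_p\,I[\alpha_\eta]+\phi_\pi\,I[\alpha_\lambda].$$
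For fixed $\eta$, the left-hand side and the first term of the right-hand side are polynomials in $T=\eta-\zeta$, of degree less than $N$.\qed

The second condition expresses that $\Psi_2$ contains no logarithm. It is an obstruction of the kind introduced by Poincar\'e (\cite{Poi}, Chapter V), a residue replacing the average on a periodic orbit.

{\bf 5.2. Proposition.} We have $\{\phi,S\}=0$, where
$$S=p^{-3}\Bigl(\alpha_\eta D^2A-\alpha D^2\alpha+2(D\alpha)^2\Bigr).\eqno(5.2)$$

{\sl Proof.} Denote by $\res$ the coefficient of $1/y$. Since $\res K=0$, the series $K$ has a termwise primitive
$$\chi=K_0y+2K_1y^{1/2}-2K_3y^{-1/2}-\cdots$$
By $(4.2)$, $\Psi_1+\{\phi,\chi\}$ does not depend on $y$. Therefore
$$0=\res\partial_y\Psi_2=\res\{\{\phi,\chi\},K\}.$$
The sum of $\{\{\phi,\chi\},K\}$ and $\{\{\phi,K\},\chi\}$ is a derivative with respect to $y$, and has no residue. Their difference is $\{\phi,\{\chi,K\}\}$ by the Jacobi identity. So $\phi$ commutes with
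$$\res\{\chi,K\}=4\{K_1,K_3\}={1\over4}\Bigl\{{\alpha\over p},{D^2A\over p}\Bigr\}.$$
Using $\partial_s(D^2A)=-2D\alpha$, we find that the last bracket is $-S$.\qed

The function $p^3S$ is a polynomial of degree two in $s$. Its leading coefficient is
$$\sigma[\alpha]=3\alpha_\eta^2-\alpha\alpha_{\eta\eta}.\eqno(5.3)$$

\bigskip
\centerline{\bf 6. Functions with finitely many poles}
\bigskip

{\bf 6.1. Definition.} We say that a function of $\eta$ {\it has $k$ poles} if it is a finite sum $\sum_a\alpha_a$, where
$$\alpha_a=\sum_{j=0}^{k_a-1}m_{aj}\,\xi_a^{-j-1/2},\qquad\xi_a=\eta-z_a,\qquad m_{a,k_a-1}\neq0,\qquad\sum_ak_a=k,$$
and the $z_a$ are distinct. We call $k_a$ the multiplicity of the pole $z_a$.

{\bf 6.2. Lemma.} Let $f$ be $\eta^{-1/2}$ times a convergent power series in $1/\eta$. Let $C$ be a nonzero polynomial, whose roots $z_a$ have multiplicities $n_a$. If $C(\zeta)I[f](\eta,\zeta)$ is a polynomial in $\zeta$ of bounded degree, then $f$ is a linear combination of the $\xi_a^{-j-1/2}$, $1\leq j\leq n_a$. In particular $f=0$ if $C$ is constant.

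{\sl Proof.} Set $R=I[f]$. The derivative of $(\eta-\zeta)^{1/2}R$ with respect to $\eta$ is $(\eta-\zeta)^{-1/2}f(\eta)$. In other words,
$${1\over2}R+(\eta-\zeta)R_\eta=f(\eta).$$
We insert the decomposition into partial fractions
$$R=\sum_{j\geq0}Q_j(\eta)\zeta^j+\sum_a\sum_{j=1}^{n_a}c_{aj}(\eta)(\zeta-z_a)^{-j}$$
and identify the coefficients. For $j\geq1$ we get
$$Q_{j-1}'={1\over2}Q_j+\eta Q_j',\qquad{1\over2}c_{aj}+\xi_ac_{aj}'=c_{a,j+1}',$$
and the constant term gives $f=Q_0/2+\eta Q_0'-\sum_ac_{a1}'$. By descending induction, the $Q_j$ are polynomials, and $c_{aj}$ is a linear combination of the $\xi_a^{-m-1/2}$, $0\leq m\leq n_a-j$. So $f$ has the stated form, up to a polynomial. This polynomial vanishes, since $f$ tends to zero at infinity.\qed

We will apply this lemma to $f=\alpha_\eta$. It then says that the poles of $\alpha$ are roots of $C$, with $k_a\leq n_a$.

{\bf 6.3. The quadratic form $\sigma$.} If $\alpha=\sum\alpha_a$ has finitely many poles, then
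$$\sigma[\alpha]=\sum_a\sigma[\alpha_a]+\sum_{a<b}\sigma_{ab},\qquad\sigma_{ab}=6\alpha_a'\alpha_b'-\alpha_a''\alpha_b-\alpha_a\alpha_b''.$$
The first sum is rational, while $\sigma_{ab}$ is $(\xi_a\xi_b)^{1/2}$ times a rational function. Recall that $1$ and these square roots are linearly independent over the rational functions. We will use three facts.

(a) If $k_a=1$, then $\sigma[\alpha_a]=0$. If $k_a\geq2$, then $\sigma[\alpha_a]$ has a pole of order exactly $2k_a+1$ at $z_a$, and no other pole. Indeed $\sigma[\xi^{-m}]=m(2m-1)\xi^{-2m-2}$.

(b) The function $\sigma_{ab}$ is not identically zero. Indeed, near $z_a$ we have $\alpha_a\sim c\,\xi_a^{-m}$ and $\alpha_b\sim c'\xi_a^j$, with $m>0$ and $j$ a nonnegative integer. The coefficient of $\xi_a^{j-m-2}$ in $\sigma_{ab}$ is $-cc'\bigl(6mj+m(m+1)+j(j-1)\bigr)\neq0$.

(c) If both poles are simple, $\sigma_{ab}=-{3\over4}m_{a0}m_{b0}(z_a-z_b)^2(\xi_a\xi_b)^{-5/2}$.

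\bigskip
\centerline{\bf 7. The symbols which are divisible by $p$}
\bigskip

{\bf 7.1. Proposition.} If a first integral of energy $E$ and of degree $N\geq1$ has a symbol with $C_0=0$, then $U$ is a separable field.

{\sl Proof.} Let $i\geq1$ be the smallest index such that $C_i\neq0$. The coefficient of $p^{i-1}\pi^{N-i}$ in $(5.1)$ is $iC_i(\zeta)I[\alpha_\eta]$. By Lemma 6.2, $\alpha$ has finitely many poles, which are roots of $C_i$. We restrict $\lambda$ to an open set on which the roots of $C_i$ are holomorphic, with constant multiplicities. The coefficients $m_{aj}$ are then holomorphic too, and we may assume that the $k_a$ are constant.

The primitive $A$ is the sum of the termwise primitives of the $\alpha_a$. As $S$ is quadratic in $A$, it splits as in \S6.3:
$$S=S_0+\sum_{a<b}S_{ab},$$
where $S_0$ is rational in $\eta$ and $S_{ab}$ is $(\xi_a\xi_b)^{1/2}$ times a rational function. The bracket with $\phi$, which is a polynomial in $\eta$, respects this splitting. So $\phi$ commutes with each term.

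Consider a nonzero term, and let $\psi(\eta,\lambda)\pi^mp^{-3-m}$ be its part of highest degree in $\pi$. The part of highest degree in $\pi$ of its bracket with $\phi$ gives $(3+m)\psi\,\partial_\eta C_i+iC_i\,\partial_\eta\psi=0$. Therefore
$$\psi=c(\lambda)\,C_i^{-(3+m)/i}.\eqno(7.1)$$

Suppose first that $\alpha$ has at least two distinct poles. By (b), each $S_{ab}$ has $m=2$ and $\psi=\sigma_{ab}$. By $(7.1)$, all the $\sigma_{ab}$ are proportional, and $\sum\sigma[\alpha_a]$ is a multiple of them. By the independence of the square roots, there are exactly two poles, and $\sum\sigma[\alpha_a]=0$. By (a), both poles are simple. By (c) and $(7.1)$, $C_i^{1/i}$ is proportional to $(\xi_1\xi_2)^{1/2}$.

We now have $\alpha=m_1\xi_1^{-1/2}+m_2\xi_2^{-1/2}$, where $m_1$ and $m_2$ could depend on $\lambda$. With a prime for $d/d\lambda$, Formula $(5.2)$ gives
$$p^3S_0=\sum_{a=1}^2\Bigl(2m_am_a'(s+z_a')\,\xi_a^{-2}+2(m_a'^2-m_am_a'')\,\xi_a^{-1}\Bigr).$$
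If $m_1$ or $m_2$ is not constant, $(7.1)$ applies with $m=1$. It says that the nonzero function $\sum m_am_a'\xi_a^{-2}$ is proportional to $(\xi_1\xi_2)^{-2}$. This is impossible, since the latter has nonzero residues. So $m_1$ and $m_2$ are constant, and Lemma 3.2 applies.

Suppose now that there is a single pole, of multiplicity $k$. If $k\geq2$, then (a) and $(7.1)$ show that $C_i$ vanishes there at the order $i(2k+1)/5$. As $\deg C_i\leq i$, we get $k=2$. So $k\leq2$ in any case, and Lemma 3.2 applies again.\qed

Relation $(7.1)$ plays the role of the holomorphic differential that Birkhoff and Kolokoltsov \cite{Kol} attach to a polynomial first integral on a surface.

\bigskip
\centerline{\bf 8. The other symbols}
\bigskip

We now consider a first integral of degree $N\geq1$ with $C_0\neq0$, and we assume in the whole section that $U$ is not a separable field. We restrict $\lambda$ to a disc where $C_0$ does not vanish.

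{\bf 8.1. Lemma.} There are a nowhere vanishing function $\kappa(\lambda)$ and constants $c_l$ such that $M_l=c_l\kappa^l$ for all $l$, and $C_1=NC_0\,\eta\,\kappa'/\kappa$.

{\sl Proof.} By Proposition 4.3, $b=C_1/(NC_0)$ has the form $\beta(\lambda)\eta+\beta_0(\lambda)$. The coefficient of $\pi^{N-1}$ in $(5.1)$ shows that $I[\alpha_\lambda]+b(\zeta)I[\alpha_\eta]$ is a polynomial in $\zeta$. An integration by parts gives
$$b(\zeta)\,I[\alpha_\eta]=I\bigl[b\,\alpha_\eta+\beta\alpha/2\bigr]-\beta\,\alpha(\eta,\lambda).$$
By Lemma 6.2 with $C=1$, we get $\alpha_\lambda+b\,\alpha_\eta+\beta\alpha/2=0$. In terms of $(3.1)$, this reads
$$M_l'=l\beta M_l+(l-1/2)\beta_0M_{l-1}.$$
For $l=1$ we find $\beta_0=0$, since $M_1=0$ and $M\neq0$. We choose $\kappa$ such that $\kappa'/\kappa=\beta$.\qed

As $U$ is not the Kepler field, some $M_l$ with $l\geq2$ is not zero. So $\kappa$ is determined by $U$, up to a constant factor.

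{\bf 8.2. Adapted coordinates.} Set $w=\eta/\kappa$ and $d\mu=d\lambda/\kappa$. The conjugate momenta are $p_w=\kappa p$ and $p_\mu=\kappa\pi+\kappa'\eta p$. By Lemma 8.1,
$$\alpha=\kappa^{-1/2}f(w),\qquad A=\kappa^{1/2}g(w),\qquad g'=f,$$
$$\phi=\sum_{i=0}^NG_i(w,\mu)\,p_w^ip_\mu^{N-i},\qquad G_0=C_0\kappa^{-N},\quad G_1=0,\quad\deg_wG_i\leq i.$$
We set $G_i=0$ for $i>N$.

We rewrite the first condition. Since $I[\alpha_\lambda]+b(\zeta)I[\alpha_\eta]$ is a polynomial in $\zeta$, and $\phi_p-b\phi_\pi=\kappa\,\partial\phi/\partial p_w$, Proposition 5.1 shows that $G_i(\zeta/\kappa,\mu)I[\alpha_\eta]$ is a polynomial in $\zeta$ for each $i\geq2$. By Lemma 6.2:

\smallskip
\noindent$(8.1)$\quad If $i\geq2$ and $G_i\neq0$, then $f$ has at most $i$ poles, and $G_i$ vanishes at each of them at an order at least equal to its multiplicity.
\smallskip

We rewrite the second condition. We have $\alpha_\eta=\kappa^{-3/2}f'$ and
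\begin{align*}
D^2A&=\kappa^{1/2}\Bigl(\bigl({\textstyle{1\over4}\beta^2+{1\over2}\beta'}\bigr)g+\beta f\,Dw+f'(Dw)^2+f\,D^2w\Bigr),\\
D\alpha&=\kappa^{-1/2}\Bigl(-{\textstyle{1\over2}}\beta f+f'\,Dw\Bigr),\\
D^2\alpha&=\kappa^{-1/2}\Bigl(\bigl({\textstyle{1\over4}\beta^2-{1\over2}\beta'}\bigr)f-\beta f'\,Dw+f''(Dw)^2+f'\,D^2w\Bigr).
\end{align*}
In $(5.2)$, the terms in $D^2w$ and the terms linear in $Dw$ cancel. As $Dw=-p_\mu/(\kappa p_w)$, we are left with
$$S=\sigma(w)\,{p_\mu^2\over p_w^5}+J(\mu)\,{\rho(w)\over p_w^3},\eqno(8.2)$$
where
$$\sigma=3f'^2-ff''={1\over2}f^4(f^{-2})'',\qquad\rho={1\over2}(g^2)'',\qquad J={1\over2}\kappa\kappa''-{1\over4}\kappa'^2.$$
Primes on $\kappa$ and $\beta$ are derivatives with respect to $\lambda$. If $\sigma$ or $\rho$ were zero, $f^{-2}$ or $g^2$ would be affine, and $U$ would be the Kepler field. So neither is zero.

{\bf 8.3. Proposition.} The field $U$ has an axis of symmetry, and $C_0$ is a constant multiple of $\kappa^N$.

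{\sl Proof.} The coefficient of $p_\mu^{N+1}p_w^{-5}$ in $\{\phi,S\}$ is $2\sigma\,\partial_\mu G_0$. So $G_0$ is a nonzero constant, which is the second assertion.

The function $f$ cannot have at most two poles, since Lemma 3.2 would then apply to $\alpha=\kappa^{-1/2}f(\eta/\kappa)$. By $(8.1)$, $G_2=0$. The coefficient of $p_\mu^{N-1}p_w^{-3}$ in $\{\phi,S\}$ now gives
$$5\sigma\,\partial_wG_3+3G_3\,\sigma'=-NG_0\,{dJ\over d\mu}\,\rho.\eqno(8.3)$$

We claim that $G_3=0$. Otherwise $f$ has exactly three poles. By $(8.1)$, for a generic $\mu$, $G_3=c\prod\xi_a^{k_a}$ with $c\neq0$, where now $\xi_a=w-z_a$. There are three cases.

Suppose that the three poles are simple. We keep in $(8.3)$ the terms containing $(\xi_1\xi_2)^{1/2}$. By (c), the left-hand side has order exactly $-5/2$ at $z_1$, since $5-15/2\neq0$. The right-hand side is a multiple of $\bigl((\xi_1\xi_2)^{1/2}\bigr)''$, which has order $-3/2$. This is a contradiction.

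Suppose that there is a double pole. At this pole, $\sigma$ has order $-5$ and $G_3$ has order $2$. The left-hand side of $(8.3)$ has order exactly $-4$, since $10-15\neq0$. But $\rho$ has order $-3$, and we have a contradiction again.

Suppose that there is a triple pole, so that $f=M\xi^{-1/2}+d\,\xi^{-3/2}+Q\,\xi^{-5/2}$ with $Q\neq0$. Then
\begin{align*}
\sigma&=10Q^2\xi^{-7}+10dQ\,\xi^{-6}+(3d^2-2MQ)\xi^{-5},\\
\rho&={\textstyle{8\over3}}Q^2\xi^{-5}+8dQ\,\xi^{-4}+\bigl(4d^2-{\textstyle{8\over3}}MQ\bigr)\xi^{-3}.
\end{align*}
The left-hand side of $(8.3)$ is $-30c\,(2Q^2\xi^{-5}+dQ\,\xi^{-4})$. It is proportional to $\rho$ only if $d=0$ and $MQ=0$. As $M\neq0$, the claim is proved.

Equation $(8.3)$ now says that $J$ is constant. But $dJ/d\lambda=\kappa\kappa'''/2$. So $\kappa=\la k,\nu\ra$ for some nonzero $k\in\C^3$, and $Y_l$ coincides with $c_l\la k,\cdot\ra^l$ on the isotropic cone. Some $Y_l$ with $l\geq2$ is nonzero, and it is real. So $\bar k$ is proportional to $k$, and we may take $k$ real. The restrictions of the $Y_l$ to the cone are invariant under the rotations about $k$. Then so are the $Y_l$, and so is $U$.\qed

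\bigskip
\centerline{\bf 9. The classification. Examples.}
\bigskip

{\bf 9.1. Theorem.} Let $U$ be a real harmonic function outside a ball of $\R^3$, tending to zero at infinity, with total mass $M\neq0$. Suppose that $U$ is not one of the fields (i), (ii), (iii), and let $E>0$. If $U$ has no axis of symmetry, every first integral of energy $E$, in the sense of Definition 2.1, is constant. If $U$ has an axis of symmetry, every such first integral is a polynomial in the angular momentum $L$ about this axis.

{\bf 9.2. Corollary.} Let $U$ be a real harmonic function outside a ball of $\R^3$, tending to zero at infinity, with $M\neq0$. The following properties are equivalent.

(a) System $(1.1)$ has, outside a ball, a first integral which is polynomial in the velocity and is not classical.

(b) The field $U$ is one of the fields (i), (ii), (iii).

(c) System $(1.1)$ has, outside a ball, three independent first integrals in involution, of degree at most two in the velocity.

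{\bf 9.3. The proofs.} We begin with the theorem. Let $F$ have degree $N\geq1$. By Proposition 7.1, its symbol has $C_0\neq0$. By Proposition 8.3, $U$ has an axis of symmetry. This proves the first statement.

Suppose there is an axis. The same two propositions apply to $L$, whose coefficient $C_0$ is thus a nonzero multiple of $\kappa$. The coefficient $C_0$ of $F$ is a multiple of $\kappa^N$. We can therefore choose a constant $c$ such that the symbols of $F$ and $cL^N$ have the same $C_0$. If $F-cL^N$ had degree $N$, its symbol would contradict Proposition 7.1. So it has a smaller degree, and we conclude by induction on $N$.

We pass to the corollary. The implication (b) $\Rightarrow$ (c) is the classical separation of variables; the field (iii) has St\"ackel's form in the ellipsoidal coordinates $x_1,x_2,x_3$. The implication (c) $\Rightarrow$ (a) is clear. Suppose that (b) fails, and let $F$ be a polynomial first integral. Assume for instance that there is an axis. By the theorem, $F$ is a polynomial in $L$ on each level of large energy.

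Fix a point $q$ outside the axis. The polynomial $F(q,\cdot)$ then depends only on $\|\dot q\|$ and on the azimuthal component of $\dot q$. So it coincides at $q$ with a polynomial $F_1(H,L)$. On each level of large energy, $F-F_1(H,L)$ is a polynomial in $L$ which vanishes on an interval, and thus is zero. Being polynomial in the velocity, it is zero at all energies. So (a) fails. Without an axis the argument is the same, with $L$ omitted.\qed

{\bf 9.4. Examples.} For a separable field, $\alpha$ has at most two poles. This is easy to test.

The field of $n$ distinct fixed centers with nonzero masses has $n$ poles for a generic $\lambda$. If $n\geq3$ and the total mass is not zero, its only polynomial first integrals are the classical ones, whatever the positions and the signs of the masses. The same is true for a multipole expansion with $M\neq0$ which stops at a degree $l\geq2$, since it has one pole of multiplicity $l+1$. This includes all the truncated geopotentials, zonal or not, of a nonrotating planet.

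Consider a homogeneous ellipsoid with semi-axes $\sqrt{a_i}$, which is not a ball, and set $a=\sum a_i\nu_i^2$. The quotient $M_l/(2^l\gamma_lM)$ is the mean value of $\la c,\nu\ra^l$ as $c$ runs over the body. For $l=2,3,4$ these mean values are $a/5$, $0$ and $3a^2/35$. By the proof of Lemma 3.2, a separable field with $M_2\neq0$ and $M_3=0$ has the form $(3.3)$, for which the fourth mean value is the square of the second. As $3/35\neq1/25$, the exterior field of the ellipsoid has only classical polynomial first integrals.

{\bf 9.5. Remark.} The hypothesis $M\neq0$ is used in Lemma 3.2, in Lemma 8.1 and in the last case of Proposition 8.3. We have not treated the fields of zero total mass, which occur in electrostatics. Nor do we claim anything about a first integral which exists only on one level of energy $E\leq0$: the orbits then no longer cross the sphere at infinity transversally.

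\end{document}
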